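# On the logarithmic correction to the correlation length of the two-dimensional random-bond Ising ferromagnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider square-lattice Ising ferromagnets with independent random couplings of small but fixed spread $\epsilon$. For a class of distributions that includes the uniform one, we prove that the averaged and the typical correlation lengths both lie between constant multiples of $t^{-1}[1+\epsilon^2\ln(1/t)]^{1/2}$. The constants do not depend on $\epsilon$, and self-duality is not assumed. For these models $\nu=1$, the logarithmic exponent is $\tilde\nu=1/2$, and weak universality is excluded.

---

Bond disorder is marginal for the two-dimensional Ising model, so the Harris criterion [1] does not decide its effect. Replica calculations [2] predict that the correlation length diverges like

$$\xi_*(t)=|t|^{-1}\left[1+\epsilon^2\ln(1/|t|)\right]^{1/2},\qquad t=(T-T_c)/T_c, \tag{1}$$

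where $\epsilon$ measures the disorder. The competing scenario of weak universality has a pure power law with a disorder-dependent $\nu$ [3]. Aarão Reis, de Queiroz and dos Santos [4] supported (1) by fitting transfer-matrix data on strips of width at most 12. Their later study [5] noted that such fits cannot by themselves separate the two pictures. Larger simulations also favour (1) [6].

On the rigorous side, Ref. [7] gives $\nu\ge1$ for a finite-size correlation length. Mahfouf [8] proved conformal invariance for disorder that vanishes with the system size. Recent preprints [9] treat fixed weak two-valued disorder at $T_c$. They obtain SLE interfaces and, conditionally, logarithmic fluctuations of spin correlations. These results do not determine the divergence of the correlation length.

Here we prove (1). The couplings are $J_e=1+\epsilon\phi(\omega_e)$, where the $\omega_e$ are independent standard Gaussians and $\phi:\mathbb R\to[-1,1]$ is Lipschitz, nondecreasing and nonconstant. We define $T_c$ by the onset of magnetization. Let $\Gamma(n)=\sup_{|x|\ge n}\langle\sigma_0\sigma_x\rangle$ in the free infinite-volume state, and let $\mathbb E$ denote the disorder average.

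**Theorem.** *There are $\epsilon_0,t_0,c,C>0$, depending only on $\phi$, with the following property. For $0<\epsilon\le\epsilon_0$ and $0<t\le t_0$, all limit points as $n\to\infty$ of*

$$-n^{-1}\ln\mathbb E\,\Gamma(n)\qquad\text{and, almost surely, of}\qquad -n^{-1}\ln\Gamma(n)$$

*lie in $[c/\xi_*(t),\,C/\xi_*(t)]$. For $-t_0\le t<0$ the same holds for the spins of the dual model.*

The proof uses Chelkak's representation of an Ising model as a surface in Minkowski space, whose mean curvature is the fermion mass [10]. Disorder wrinkles this surface, and timelike wrinkles reduce its area. We show that if a fraction $Z^2$ of the area survives up to some scale, the next scale removes a further relative amount of order $\epsilon^2Z^2$. Hence $Z^{-2}\asymp1+\epsilon^2\ln L$ at length $L$. A temperature shift produces a curvature of order $Zt$, which gives (1).

The idea of deforming the surface with the couplings is due to Mahfouf [8]. The combination of excess decay with concentration comes from stochastic homogenization [11], where a similar recursion governs superdiffusion [12]. The loss of area is the Lorentzian counterpart of the excess area of a fluctuating membrane [13].

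Below, $\lesssim$ and $\asymp$ hide constants independent of $\epsilon$ and of all lengths.

*Fermions and surfaces.* Colour $\mathbb Z^2$ as a checkerboard and put the spins on the black vertices. Each unit square $e$ then carries one bond, and we set $\tan(\theta_e/2)=\tanh\beta J_e$. For an edge $k$, let $n_k\in\mathbb C$ be a square root of the vector from its white to its black end. Set $n_{ek}=n_ke^{\pm i(\theta_e-\pi/4)/2}$, with the upper sign if the counterclockwise boundary of $e$ runs along $k$ from white to black.

A real function $f$ on edges is a *solution* if there are vectors $F^f_e\in\mathbb R^2$ with

$$f(k)=F^f_e\cdot n_{ek}\qquad(k\in\partial e). \tag{2}$$

This is the propagation equation for Kadanoff–Ceva fermions. Opposite edges of $e$ have orthogonal $n_{ek}$. Two solutions therefore define a function $H_{fg}$ on vertices by $H_{fg}(\text{black})-H_{fg}(\text{white})=f(k)g(k)$. We use two known facts.

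**(F1)** [10,14] Let $a$ be a boundary spin of a rectangle $\Omega$ with free boundary conditions, and put $\theta=0$ on the bonds leaving $\Omega$. There is an $f$, zero outside $\Omega$, that satisfies (2) except on such bonds at $a$. It obeys $|f(k)|\le\langle\sigma_a\sigma_x\rangle_\Omega$, where $x$ is the black end of $k$. The function $H=H_{ff}$ lies in $[0,1]$, vanishes outside $\Omega$, and obeys the maximum principle away from $a$. At boundary spins, $H(x)=\langle\sigma_a\sigma_x\rangle_\Omega^2$.

**(F2)** [10, Lemma 2.3 and Sec. 2; 15] For doubly periodic critical couplings, the periodic solutions form a two-dimensional space. For a suitably oriented basis $f,g$, put

$$u=H_{ff},\quad v=H_{fg},\quad w=H_{gg},\qquad z=\tfrac12(u-w)+iv,\quad h=\tfrac12(u+w).$$

Then $z$ maps the unit squares to a tiling of the plane by nondegenerate quadrilaterals, and $r_e=F^f_e\wedge F^g_e>0$. The function $h$ extends to a 1-Lipschitz function of $z$.

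We call $S=(z,h)\in\mathbb R^{2,1}$ the surface. A change of basis acts on it by a Lorentz transformation and a dilation. Together with translations, these are the *changes of frame*. The pure model has $S^0(x)=(x,\pm\frac12)$ and $r_e=2$. Direct evaluation from (2) gives

$$\oint_e u\,dv=\tfrac14\sin2\theta_e\;r_e|F_e^f|^2,\qquad \oint_e v\,dw=\tfrac14\sin2\theta_e\;r_e|F_e^g|^2 . \tag{3}$$

The sum is twice the area of the tile, so $r_e^2\lesssim\text{area}(e)$.

The first lemma extends Park's comparison principle (see [10]) to unequal couplings.

**Lemma 1.** *Let $f,f'$ be solutions on a lattice square for angles $0\le\theta_e\le\theta_e'<\pi/2$, one of them nowhere zero. Then $H_{ff}-H_{f'f'}$ attains its maximum on the boundary.*

*Proof.* Let $x,x'$ be the black corners of $e$. Let $f_1,f_2$ be the values on the two edges of $e$ at $x$, with signs chosen so that the corresponding $n_{ek}$ make an acute angle. For $\theta_e>0$, (2) gives

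$$H_{ff}(x')-H_{ff}(x)=\frac{\cos\theta_e}{\sin^2\theta_e}\left[(f_1^2+f_2^2)\cos\theta_e-2f_1f_2\right]. \tag{4}$$

Suppose the maximum is attained at $x$. Then $|f|\ge|f'|$ on the edges at $x$, so $f\ne0$ there. Since $n_k$ makes half a turn around $x$, some $e$ has $f_1f_2<0$, which forces $\theta_e>0$. For this $e$, the right side of (4) is positive, increasing in $|f_1|,|f_2|$, and decreasing in $\theta_e$. So $x'$ is also a maximizer, with strictly larger $H_{ff}$. Repeating this step leads to the boundary.

For white $x$, exchange the colours and the two solutions, and replace $H,\theta$ by $-H,\pi/2-\theta$. ∎

*The linearized equation.* For any direction of $f$ in (F2) such that $f$ is nowhere zero, define

$$\mathcal LU(e)=\oint_e\frac gf\,dU=\sum_{x\in e}\mathcal L_{ex}U(x).$$

Only finitely many directions are excluded. The row and column sums of $\mathcal L$ vanish by telescoping. The ratio $g/f$ runs monotonically once around the projective line along each $\partial e$, and once around each vertex. Each row and each column therefore has exactly one negative entry.

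These entries match squares with vertices, so $\mathcal L$ and its transpose both generate random walks. Since $\mathcal Lu=\mathcal Lv=0$, they are the forward and backward walks on the "S-graph" $z+h$ of Ref. [10]. A third known fact applies to them.

**(F3)** [16, Sec. 6; 10, Sec. 2] Suppose $|h|\le\delta$ on a disc in the $z$ plane. Then nonnegative harmonic functions of either walk satisfy Harnack's inequality, with an absolute constant, on subdiscs of radius at least $C\delta$. Bounded harmonic functions are therefore Hölder continuous down to that scale.

Dots will denote derivatives along a family of critical periodic couplings. Critical temperatures are Lipschitz in the couplings by Griffiths' inequality. The solution space has constant dimension, so $S$ can be chosen locally Lipschitz too. Differentiating (2) gives

$$\mathcal L\dot u(e)=-2r_e\dot\theta_e,\qquad\text{and hence}\qquad\sum_{\text{period}}r_e\dot\theta_e=0. \tag{5}$$

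Let $G_K(x,e)\ge0$ be the Dirichlet Green function of $-\mathcal L$ in a lattice square $K$. The next bound needs no regularity of the surface, and will control rare regions.

**Lemma 2.** $\sum_e[r_eG_K(x,e)]^2\lesssim(\operatorname{osc}_Ku)^2$.

*Proof.* Write $G=G_K(x,\cdot)$. The transposed equation says that $-(g/f)\,dG$, defined across edges, has a primitive $\tilde G$ with unit monodromy around $x$ and no other. Thus $y=\tilde Gf+Gg$ is a multivalued solution. The forms

$$dV=\tilde G\,du+G\,dv,\qquad dW=\tilde G^2du+2\tilde GG\,dv+G^2dw$$

are closed on the surface. With $h_i=\partial h/\partial z_i$, the densities of $du\wedge dV$ and $dV\wedge dW$ are

$$G(1+h_1),\qquad G\left[\tilde G^2(1+h_1)+2\tilde GGh_2+G^2(1-h_1)\right].$$

Both are nonnegative because $|\nabla h|\le1$. By (3) applied to $f,y$, their sum has integral $\gtrsim(r_eG)^2$ over the tile $e$.

Let $S,V,W$ vanish at $x$. One turn around $x$ changes $(V,W)$ into $(V+u,\,W+2V+u)$. Cut from $x$ to $\partial K$ along the curve $z_1+\vartheta h=0$, with generic $\vartheta\uparrow1$. This curve is a graph of slope $O((1-\vartheta)^{-1/2})$, and $u=(1-\vartheta)h$ on it. Integrals along the cut that contain a factor $u$ therefore tend to zero. The cut crosses each edge at most once, so five consecutive sheets contain a complete copy of every tile.

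Along $\partial K$ we have $dV=(y/f)\,du$ and $dW=(y/f)\,dV$. The jumps of $y/f$ there are, up to a common sign, the exit probabilities of the walk. So $y/f$ is monotone, and we may take $|y/f|\le5$ on the five sheets.

Put $R=\operatorname{osc}_Ku$. Integration by parts shows that $V$ and $W$ vary by $O(R)$ along $\partial K$. Between the two ends, $W$ changes by $\pm10V+o(1)$. Hence $V=O(R)$ on $\partial K$.

Now apply Stokes' formula to $u\,dV+V\,dW$. The outer boundary contributes $O(R^2)$. The two cuts together contribute $\pm5V^2+o(1)$, evaluated at their endpoint, which is also $O(R^2)$. ∎

We write $jK$ for the concentric dilate of $K$.

**Lemma 3.** *Let $K$ have side $\ell$, and let $|S(x)-(x,0)|\le\delta\ell$ on $4K$, with $\delta$ small. The following hold with absolute constants.*

*(a) $G_K(x,\cdot)\le G_{K'}(x,\cdot)+C$, where $K'$ has centre $x$ and side $\ell/10$.*

*(b) If $\mathcal LU=0$ and $|U|\le1$ in $K$, then on $\frac12K$ the function $U$ is within $C\delta^c$ of an ordinary harmonic function.*

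*(c) For $x\in\frac12K$, $e\in\frac34K$ and $|x-e|\ge\delta^c\ell$, the function $G_K(x,e)$ equals $(2\pi)^{-1}\ln(\ell/|x-e|)$ plus a bounded harmonic function of $x$, up to $O(\delta^c)$.*

*Proof.* Rescale so that $\ell=1$. For smooth $\psi(u,v)$,

$$\mathcal L\psi(e)=\oint_e(\psi_u\,dv+\psi_v\,dw)=\int_e\left[\nabla^2\psi+h_1(\psi_{uu}-\psi_{vv})+2h_2\psi_{uv}\right]d^2z .$$

Also $\psi-\bar\psi=-\sum_eG_K\,\mathcal L\psi$, where $\bar\psi$ is the $\mathcal L$-harmonic extension of the boundary values.

The choice $\psi=u^2+v^2$ gives $\int G_{2K}\,d^2z\le C$. By (F3) for the transpose, $G_{2K}\le C$ on $\frac32K$ at distance at least $1/100$ from $x$. The maximum principle for $G_{2K}-G_{K'}$ now gives (a).

Iterating (a), the integral of $G_K$ within distance $\rho\ge C\delta$ of $x$ is $O(\rho^2\ln(2/\rho))$. Away from $x$ and $\partial K$, the function $G_K$ is Hölder continuous by (F3). Moreover $\nabla h$ has mean $O(\sqrt\delta)$ on squares of side $\sqrt\delta$. Taking $\rho$ to be a small power of $\delta$, we obtain

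$$\psi-\bar\psi=-\int G_K\nabla^2\psi\,d^2z+O(\delta^c\|\psi\|_{C^3}).$$

For (b), use this on $\frac34K$. Take for $\psi$ the harmonic extension of $U$ from a square larger by $\rho$. Then $\|\psi\|_{C^3}\lesssim\rho^{-3}$, and $\psi-U=O(\rho^c)$ on $\partial(\frac34K)$ by (F3).

For (c), take for $\psi$ the logarithm centred at $e$ and mollified at scale $\rho$, and apply (b) to $\bar\psi$. ∎

*Response of the surface.* Let the period be $L=2^N$. A *box* $B$ of level $l\in\{1,\dots,N\}$ is a dyadic square of side $\ell=2^l$. Its $k$-th ancestor is $B^{(k)}$, and the period cell is $\mathbb T$. A *chain* is a sequence $B=B_0\supset B_1\supset\cdots$ of successive children down to level 1. Put

$$\eta(B)=\inf_{\text{frames}}\ \ell^{-1}\max_{25B}|S-S^0| .$$

Call $B$ *good* if $\eta(B)<\eta_0$. Quantities attached to a good box are measured in an optimal frame. The frames of a good box and a good child differ by $O(\eta_0)$.

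We first fix a large level $l_*$, and then a small constant $\eta_0\ll2^{-l_*}$. Constants may now depend on $\eta_0$, except in terms written as $O(\cdot)$ of a power of $\eta_0$.

To measure a variation $\dot\theta$, let $\tau(B)=\ell^{-1}\sum_{e\in5B}r_e|\dot\theta_e|$ if $B$ is good. Otherwise let $\tau(B)=\|\dot\theta\|_{5B}$, the Euclidean norm on $5B$. Define

$$\mathcal V(B)=\sum_{n\ge0}2^{-n/2}\Big(\sum_{B'\subset5B,\ \text{level }l-n}\tau(B')^2\Big)^{1/2},\qquad \mathcal R(B)=\sum_{k=0}^{N-l}2^{-k/2}\,\mathcal V(B^{(k)}).$$

By Cauchy–Schwarz, the mean of $\mathcal V(B_n)$ over all chains is $\lesssim2^{-n/2}\mathcal V(B)$. Therefore

$$\operatorname{mean}\mathcal R(B_n)\lesssim(n+1)2^{-n/2}\,\mathcal R(B). \tag{6}$$

Finally, let $\ell\,\mathcal D(B)$ be the uniform distance on $25B$ from $\dot S$ to the infinitesimal changes of frame.

**Lemma 4.** *Let $B$ and its ancestors be good.*

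*(a) Along any chain of good boxes, $\mathcal D(B)\lesssim\sum_n2^{n/10}\mathcal R(B_n)$.*

*(b) If at least half of the chains are good, then $\mathcal D(B)\lesssim\mathcal R(B)$. Moreover, with $\delta=\eta(B)+1/\ell$ and up to an infinitesimal change of frame, on $\frac32B$ we have*

$$\dot S=(0,\Phi)+\text{harmonic}+O(\delta^c\ell\,\mathcal R(B)),\qquad \Phi(x)=\frac1\pi\sum_{e\in3B}r_e\dot\theta_e\ln\frac{\ell}{|x-e|+\delta^c\ell}. \tag{7}$$

*The harmonic term is $O(\ell\,\mathcal R(B))$.*

*Proof.* We first bound the potential of the sources. Fix $x\in5B$, and let $B_n(x)$ be the box of level $l-n$ containing $x$. Apply Lemma 3(a) to successively halved squares centred at $x$, for as long as $B_n(x)$ is good.

At the first bad box use Lemma 2 and Cauchy–Schwarz, bounding $\operatorname{osc}u$ in the preceding frame. If instead we reach a good box of level at most $l_*$, then $r_e\asymp1$ there and Lemma 2 gives $G\le C$. Each change of frame costs a factor $1+O(\eta_0)$. Thus

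$$\sum_eG_{5B}(x,e)\,r_e|\dot\theta_e|\lesssim\ell\sum_n2^{-3n/4}\tau(B_n(x))\lesssim\ell\,\mathcal V(B). \tag{8}$$

Next, let $\ell\,\mathcal E(B)$ be the uniform distance on $25B$ from $\dot u$ to $\operatorname{span}(1,u,v)$, maximized over rotations of the frame. Subtract from $\dot u$ its Green potential in $5B^{(k)}$. Lemma 3(b) and Taylor's formula then give, for a large fixed $k$ and $l\ge l_*$,

$$\mathcal E(B)\le2^{-3k/4}\mathcal E(B^{(k)})+C\,\mathcal V(B^{(k)}).$$

At the top level, $\dot u$ is periodic up to a combination of $u$ and $v$. By (8) and (F3), the oscillation $\Theta$ of its periodic part satisfies $\Theta\le(1-c)\Theta+CL\mathcal V(\mathbb T)$. Iterating downwards gives $\mathcal E(B)\lesssim\mathcal R(B)$ at every level.

It remains to control the shear, which $\mathcal E$ does not see. Let $l\ge l_*$. Use three directions of $f$, and subtract an infinitesimal change of frame, which leaves $\mathcal E$ unchanged. This gives

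$$\dot S=(\kappa\bar x,0)+O(\ell\,\mathcal E+\delta\ell|\kappa|)\quad\text{on }25B,$$

for some $\kappa=\kappa(B)\in\mathbb C$. So $\mathcal D\lesssim\mathcal E+|\kappa|$. Comparison with the same representation for a good child $B'$ gives

$$|\kappa(B)|\le[1+O(\eta_0+1/\ell)]\,|\kappa(B')|+C\mathcal E(B)+C\mathcal E(B').$$

At levels up to $l_*$ the lattice itself excludes a shear. There we can rotate the basis so that $|f|,|g|\ge c$ on all edges. The increments of $\dot u$ and $\dot w$ are $2f\dot f$ and $2g\dot g$. Hence $\dot f$ and $\dot g$ are constant linear combinations of $f,g$, up to $O(\mathcal E)$. This says that $\mathcal D\lesssim\mathcal E$. Going up the chain proves (a), and averaging with (6) gives $\mathcal D\lesssim\mathcal R$.

For (7), split $\dot u$ into the Green potential of the sources in $3B$ and a remainder. Apply Lemma 3(c) to the first and Lemma 3(b) to the second. By the first inequality in (8), sources within $\delta^c\ell$ of $x$ contribute only a power of $\delta$ times $\ell\,\mathcal R$. The resulting $\Phi$ is the same for every direction of $f$, so it lies along the $h$ axis. ∎

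*The area lost to disorder.* Draw the bonds of $\mathbb T$ at random and repeat them periodically. Work at the critical inverse temperature $\hat\beta$ of this periodic sample.

Let $A(B)$ be the $3\times2$ mean gradient over $B$ of the bilinearly interpolated $S$. It is the average of $A$ over the four children. Let $\alpha(B)$ be the Minkowski area spanned by its columns, and put $\lambda(B',B)=\ln[\alpha(B')/\alpha(B)]$.

For a child or a neighbour $B'$ of a good box $B$, write

$$A(B')=A(B)(1+M_\parallel)+\mathbf nM_\perp ,$$

where $\mathbf n$ is the future-pointing normal of length $\alpha(B)^{1/2}$. The pair $M=(M_\parallel,M_\perp)$ does not depend on the frame. Expanding the Gram determinant gives

$$\lambda(B',B)=\operatorname{tr}M_\parallel-\left[\tfrac12+O(\eta_0)\right]|M_\perp|^2+O(|M_\parallel|^2). \tag{9}$$

The first term averages to zero over the four children.

Let $\chi$ equal 1 below $\eta_0/2$, vanish above $\eta_0$, and be linear in between. Define numbers $\Lambda_l$ by $\Lambda_1=0$ and

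$$\Lambda_l-\Lambda_{l-1}=-\mathbb E\left[\chi(\eta(B)/2)\,\lambda(B',B)\right],$$

for $B$ of level $l$. By rotation symmetry the choice of child $B'$ does not matter. The quantity $e^{-\Lambda_l}$ plays the role of $Z^2$.

We monitor each box by two random numbers. With $b$ ranging over the level-1 boxes in $B$, put

$$p(B)=\operatorname*{mean}_{b}\ \chi\big(|\lambda(b,B)+\Lambda_l|\big)\prod_{b\subseteq B'\subseteq B}\chi(\eta(B')),$$

$$m(B)=\min\Big\{1,\ [1-\chi(1-p(B))]^{20}+\tfrac14\sum_{\text{children}}e^{\lambda(B',B)}m(B')\Big\}. \tag{10}$$

At level 1 the last term of (10) is replaced by $\epsilon^2$. A bad box has $p=0$ and $m=1$. Roughly, $p$ is the fraction of well-behaved points and $m$ bounds the effective variance of the disorder.

These definitions have four consequences.

First, $m(\text{child})\le5m(B)$.

Second, if $m(B)<1$ then $B$ is good and $p(B)>1-\eta_0$. Since $r_e/\sqrt\alpha$ is frame independent, $r_e=2e^{-\Lambda_l/2}[1+O(\eta_0)]$ on all but a fraction $\eta_0$ of $B$.

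Third, put $s(B)^2=\min(1,m(B)/\epsilon^2)$. Iterate (10), using (3) on the boxes where $m=1$. This gives

$$\sum_{e\in B}r_e^2\lesssim\ell^2s(B)^2,\qquad \tau(B)\lesssim\|\dot\theta\|_{5B}\max_{B'\subset5B,\ \text{level }l}s(B'). \tag{11}$$

The first bound has an absolute constant, and holds in the frame of any nearby good box of level $l$.

Fourth, suppose the ancestors of $B$ are good. Lemma 4 and (6) then give

$$|\dot p(B)|\lesssim\mathcal R(B),\qquad |\dot m(B)|\lesssim\sum_{B'}a(B')\,m(B')^{19/20}\,\mathcal R(B'). \tag{12}$$

Here $B'$ runs over $B$ and the descendants reached through boxes with $m<1$. The weight is $a(B')=4^{-n}e^{\lambda(B',B)}$ at depth $n$.

Set

$$\Delta_l=\frac{\epsilon^2}{1+\epsilon^2l},\qquad\text{so that}\qquad\sum_{i\ge l}\Delta_i^{1+c}\lesssim\Delta_l^c .$$

Call an event *negligible at level $l$* if its probability is $O(\Delta_l^q)$, where $q$ can be prescribed at the cost of reducing $\epsilon_0$. We write $\|\cdot\|_q$ for moments over the disorder. Only finitely many values of $q$ will be needed.

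**Proposition.** *For small $\epsilon$, uniformly in $N$ and $l\le N$,*

$$e^{\Lambda_l}\asymp1+\epsilon^2l. \tag{13}$$

*Outside a negligible event, a given box of level $l$ satisfies*

$$\eta(B)\lesssim\Delta_l^{1/4}+2^{-l},\qquad1-p(B)\le\eta_0/4,\qquad m(B)\le5\epsilon^2e^{-\Lambda_l}. \tag{14}$$

*If $\beta_N$ is a median of $\hat\beta$, then $|\hat\beta-\beta_N|\le\Delta_N^{1/4}e^{\Lambda_N/2}/L$ outside an event negligible at level $N$.*

*Proof.* Fix a small $\gamma>0$. For a level-1 box $b$, let $m_l(b)$ be the maximum of $m$ over its level-$l$ ancestor and the eight neighbours of that ancestor. Put

$$\Psi_b=\max_l\ \min\{m_l(b)\Delta_l^{\gamma-1},\ \Delta_l^{-\gamma}\}.$$

We argue by continuity in $\epsilon$ at fixed $N$, under the hypothesis

$$\mathbb E\min(\Psi_b,1)\le\tfrac12\ \text{ for all }b,\qquad e^{\Lambda_l}\le\epsilon^2\Delta_l^{-1-\gamma}\ \text{ for all }l. \tag{15}$$

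This holds as $\epsilon\to0$, because then $S\to S^0$ and $m\sim\epsilon^2$. It suffices to derive from (15) both the Proposition and strict inequalities in (15), for all $\epsilon$ below a threshold independent of $N$.

Consider a unit variation $\dot\omega$ of the Gaussian variables. It produces a *direct* change $O(\epsilon|\dot\omega_e|)$ in $\theta_e$, and a *thermal* change through $\hat\beta$. When $m(\mathbb T)<1$, (5) and (11) give

$$|\dot{\hat\beta}|\lesssim L^{-1}\left[m(\mathbb T)e^{\Lambda_N}\right]^{1/2}. \tag{16}$$

**Step 1: bad boxes are rare.** We claim that $\ln\max(\Psi_b,1)$ is $C\epsilon^{1/10}$-Lipschitz in $\omega$.

Almost everywhere that its gradient is nonzero, the maximum is attained by a box $B$ whose value $m=m(B)$ satisfies $\Delta_l^{1-\gamma}<m<\Delta_l^{1-2\gamma}$. Maximality gives $m_i(b)\le m$ for $i\ge l$, and $m(\mathbb T)\le\Delta_N^{1-2\gamma}$. So (12) applies. We treat the two parts of $\dot\theta$ separately, using $\epsilon s(B')\le\epsilon^{1/2}m(B')^{1/8}$ for every box.

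By (15) and (16), $|\dot{\hat\beta}|\lesssim\epsilon\Delta_N^{-2\gamma}/L$. A box $n$ levels below $\mathbb T$ has $m\le5^nm(\mathbb T)$. By (11), the thermal part contributes to its $\mathcal R$ at most

$$C\Delta_N^{1/10}2^{-n/3}. \tag{17}$$

By (10) and Hölder's inequality, the sum of $a\,m^{19/20}$ over the boxes $k$ levels below $B'$ is at most $[1+O(\eta_0)]^ka(B')m(B')^{19/20}$. The thermal contribution to $|\dot m|$ is therefore $\lesssim m^{19/20}\Delta_N^{1/10}\le m\epsilon^{1/10}$.

For the direct part, the same Hölder estimate turns (12) into

$$|\dot m|\lesssim m^{19/20}\mathcal R(B)+\sum_{B'}a(B')\,m(B')^{19/20}\,\mathcal V(B'). \tag{18}$$

Here $\mathcal R(B)\lesssim\epsilon^{1/2}m^{1/8}$, so the first term is $\lesssim\epsilon^{1/2}m$.

Let $B''\subset9B'$ have the level of $B'$. The ancestors of $B''$ lie in the flat neighbourhoods of those of $B'$, so they have the same $\alpha$ up to a factor $1+O(\eta_0)$. Then (10) gives $m(B'')\lesssim m/a(B')$. Hence

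$$\mathcal V(B')\lesssim\epsilon^{1/2}\min\{1,m/a(B')\}^{1/8}\,\|\dot\omega\|_{9B'}.$$

Group together the boxes with $2^{-j}\le a(B')<2^{1-j}$, and put $X=2^jm$. Within a group no box contains another, so $\sum a(B')m(B')\le m$. Nearby members have comparable sizes, so the squares $9B'$ have bounded overlap. By Cauchy–Schwarz the group contributes at most

$$C\epsilon^{1/2}\,m\,X^{-1/2}\min(1,X)^{23/40}.$$

The sum over $j$ is $\lesssim\epsilon^{1/2}m$, which proves the claim.

Gaussian concentration and (15) now show that $\{\Psi_b>\frac12\Delta_l^{-\gamma}\}$ is negligible at level $l$.

**Step 2: flatness.** From now on we multiply each bounded observable of a level-$l$ box $B\supset b$ by a Lipschitz cutoff in $\Psi_b\Delta_l^\gamma$. The cutoff equals 1 below $1/2$ and 0 above $3/4$. By Step 1 it changes moments, including those of gradients, only by arbitrarily high powers of $\Delta_l$. On its support Lemma 4(b) applies.

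In moments, $\mathcal R$ will mean its supremum over unit $\dot\omega$, restricted to that support. A maximum over $4^n$ boxes costs a factor $4^{n/q}$ in $\|\cdot\|_q$. So (11), (16) and Step 1 give

$$\|\mathcal R(B)\|_q\lesssim\Delta_l^{1/2-3\gamma}.$$

We use the Gaussian Poincaré inequality [17],

$$\|Y-\mathbb EY\|_q\le C_q\big\||\nabla_\omega Y|\big\|_q .$$

It bounds by $C\Delta_l^{1/2-3\gamma}$ the fluctuations of $M$, of $p$, and of the traceless part $\mu$ of the Gram matrix of $A/\sqrt\alpha$.

The mean of $\mu$ vanishes by a quarter turn, up to cutoff errors. Let $\bar M_l$ be the mean of $M$ between neighbours in a given direction. Since $A$ averages over children, translation invariance gives

$$\bar M_{l+1}=2\bar M_l+O(\mathbb E|M|^2),\qquad\bar M_N=0.$$

As $M=O(\eta_0)$, maximizing over directions yields $|\bar M_l|\le\frac23|\bar M_{l+1}|+C\Delta_l^{1-6\gamma}$. Thus $|\bar M_l|\lesssim\Delta_l^{1-6\gamma}$. The same bound holds between child and parent, since to first order that $M$ is a linear combination of those between siblings.

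Consider the boxes near $B$ whose sizes differ from $\ell$ by at most a fixed power of $\Delta_l$. Outside a negligible event, all of them are good and have $|M|,|\mu|\le\Delta_l^{1/3}$. The columns of $A$ are difference quotients of side averages of $S$, which telescope along rows and columns of boxes. Telescoping at depth $n$ gives $\eta(B)\lesssim(n+1)\Delta_l^{1/3}+2^{-n}$. This proves the first bound in (14).

**Step 3: tangential fluctuations are smaller.** Apply (7) to $B^{(k)}$, with $\delta\asymp\Delta_l^{1/4}+2^{-l}$. For a child $B'$, the harmonic term contributes $O(2^{-k}\mathcal R(B^{(k)}))$ to $\dot A(B')-\dot A(B)$. In the frame of $B^{(k)}$, the quantities $A(B)$, $\mathbf n$ and $M$ are within $O(2^k\delta)$ of their pure values. Since $\Phi$ points along the $h$ axis, we obtain outside a negligible event

$$|\dot M_\parallel|+|\dot\lambda(B',B)|\lesssim(2^{-k}+4^k\delta^c)\,\mathcal R(B^{(k)}).$$

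With the same error, $\dot M_\perp$ is the mean of $\nabla\Phi$ over $B'$ minus its mean over $B$.

Take $2^{-k}$ to be a small power of $\delta$, subject to $k\le N-l$. The prefactor is then $\lesssim\rho_l$, where

$$\rho_l=\Delta_l^c+2^{-cl}+2^{l-N}.$$

This $c$ does not depend on $\gamma$, and we choose $\gamma\ll c$. It follows that

$$\sum_l\mathbb E|M_\parallel|^2\lesssim\sum_l\left(\rho_l^2\Delta_l^{1-6\gamma}+\Delta_l^{2-12\gamma}\right)\lesssim\epsilon^c. \tag{19}$$

Now let $b\subseteq B'\subset B$, with $B'$ of level $j$. Then $\lambda(B',B)$ is a sum of one-level increments, each carrying its own cutoff. We bound the gradient of this sum. The thermal contributions are summable by (17).

For the direct contributions at level $i$, consider the bonds whose distance from $b$ lies outside $[\Delta_i^{20}2^i,\Delta_i^{-20}2^i]$. They contribute $O(\Delta_i^2)$ to $\mathcal R$ outside a negligible event. For the far bonds this follows from the weights $2^{-k/2}$. For the near ones it follows from (3), since the intervening boxes are good.

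Each bond lies in $O(\ln(1/\Delta_i))$ of the remaining annuli. By Cauchy–Schwarz, the gradient therefore has $q$-norm at most

$$C\Big(\sum_{i\ge j}\rho_i^2\Delta_i^{1-7\gamma}\Big)^{1/2}+C\Delta_j^{1/10}\lesssim\Delta_j^c .$$

After decreasing $c$, we conclude that outside an event negligible at level $j$,

$$|\lambda(B',B)+\Lambda_l-\Lambda_j|\le\Delta_j^c. \tag{20}$$

**Step 4: sharp upper bounds.** At any fixed level, $\eta(B)\to0$ in probability as $\epsilon\to0$, uniformly in $N$. Indeed, by Step 2 every local limit of $(f,g)$ is a bounded pair of solutions of the pure model on the whole plane. By the discrete Liouville theorem, $F^f$ and $F^g$ are then constant.

Combining this with (20) and the first bound in (14) gives $\mathbb Ep(B)\to1$, uniformly in $l$ and $N$. The second bound in (14) follows from Step 2.

Now iterate (10) downwards from $B$. Stop each chain at the first box where $1-p>\eta_0/2$ or (20) fails, and use $m\le1$ there. This gives

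$$m(B)\le e^{-\Lambda_l}\operatorname*{mean}_b\Big[3\epsilon^2+C\sum_je^{\Lambda_j}\mathbf 1\{\text{the chain to }b\text{ stops at level }j\}\Big].$$

Stopping at level $j$ is negligible at that level, and $e^{\Lambda_j}$ is bounded by (15). Consequently

$$\|m(B)\|_q\le4\epsilon^2e^{-\Lambda_l},\qquad\|\mathcal R(B)\|_q\lesssim\epsilon e^{-\Lambda_l/2},\qquad\big\||\nabla_\omega\hat\beta|\big\|_q\lesssim\epsilon/L. \tag{21}$$

The last two bounds follow from the first by (11) and (16), and are taken on the support of the cutoff. In particular $\operatorname{Var}M_\perp\lesssim\epsilon^2e^{-\Lambda_l}$, up to cutoff errors.

**Step 5: the matching lower bound.** Choose a smooth $\psi$, supported in the unit square, whose mean gradient over one quadrant is nonzero. Place it on $B$ and take $\dot\omega_e=-\ell^{-1}(\nabla^2\psi)(e/\ell)$. This is a deterministic vector of bounded norm. The direct change is

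$$\dot\theta_e=2\hat\beta\cos\theta_e\;\epsilon\,\phi'(\omega_e)\,\dot\omega_e .$$

By Step 3, $\dot M_\perp$ is a sum of the $r_e\dot\theta_e$ against a kernel of size $O(1/\ell)$, with an error whose mean modulus is $O(\rho_l\epsilon e^{-\Lambda_l/2})$. We make three replacements in this sum.

- We replace $r_e$ by $2e^{-\Lambda_l/2}$. By (20) and Step 4, their ratio tends to 1 in probability as $\epsilon\to0$. By (11) and (21), its mean square over $B$ is bounded.
- We replace $\phi'(\omega_e)$ by $\mathbb E\phi'>0$, using the law of large numbers.
- We drop the thermal part. It has one sign, and by (5) its total is minus that of the direct part. That total is small because $\int\nabla^2\psi=0$.

All these errors are arbitrarily small fractions of $\epsilon e^{-\Lambda_l/2}$, provided that $\epsilon$ is small and $l_1\le l\le N-l_1$ for a large constant $l_1$. After the replacements, $\Phi$ is a multiple of order $\epsilon e^{-\Lambda_l/2}$ of $\ell\psi(x/\ell)$.

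Gaussian integration by parts gives $\|\dot\omega\|^2\operatorname{Var}Y\ge(\mathbb E\dot Y)^2$. Therefore $\operatorname{Var}M_\perp\gtrsim\epsilon^2e^{-\Lambda_l}$ at these levels.

Inserting Steps 3–5 in (9), we find

$$\Lambda_{l+1}-\Lambda_l=c_l\,\epsilon^2e^{-\Lambda_l}+o_l,\qquad\sum_l|o_l|\lesssim\epsilon^c .$$

Here $0\le c_l\le C$, and $c_l\ge c$ except at a bounded number of levels. The exponential of $\Lambda_l-\sum_{i<l}o_i$ thus has increments $\asymp c_l\epsilon^2$. This proves (13).

By (13) and (21), $\|\Psi_b\|_q^q\lesssim\sum_l\Delta_l^{\gamma q}$, which is small when $\gamma q\ge2$. So both inequalities in (15) are strict, and the continuity argument closes.

Finally, (12), (18) and (21) bound the $q$-norm of $\nabla_\omega m(B)$ by $C\Delta_l^{7/5}$. The Poincaré inequality then gives the last bound in (14). Applying it to $Le^{-\Lambda_N/2}(\hat\beta-\beta_N)$, truncated to $[-1,1]$, gives the bound on $\hat\beta$. ∎

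*Moving away from criticality.* The temperature scale that corresponds to the length $L=2^N$ is

$$t_N=\frac{e^{\Lambda_N/2}}{4\sqrt2\,L}\asymp\frac{(1+\epsilon^2\ln L)^{1/2}}{L}. \tag{22}$$

The *window* at a vertex $y$ is the square of half-side $L/8$ centred at $y$.

**Lemma 5.** *There is $\zeta_0>0$ with the following property. Let $\zeta$ lie in a compact subset of $(0,\zeta_0]$, and let $N$ be large. With probability at least $1-N^{-10}$, the following holds for all vectors $\mathbf k\ne0$, all symmetric matrices $Q$ with $\|Q\|\le1$, and all $y\in\frac18\mathbb T$.*

*There are local inverse temperatures $\beta_e$, and a nowhere zero solution for the couplings $\beta_eJ_e$, such that on the window at $y$*

$$\beta_e=\beta_N-\zeta t_N(\operatorname{tr}Q\pm10^{-6}),$$

$$H_{ff}(x)=\mathbf k\cdot(x-y)+\zeta|\mathbf k|\Big[\frac{(x-y)\cdot Q(x-y)}{2L}\pm10^{-6}L\Big].$$

*Here $\pm$ denotes an error of at most the stated size.*

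*Proof.* Let $n_0$ be a large multiple of $\ln(1/\Delta_N)$. Require the bound on $\hat\beta$, and require (14) for all boxes down to depth $n_0$ below $\mathbb T$. This event has the stated probability because $\Delta_N\le1/N$. The rest of the proof is deterministic.

Take a periodic $\psi$ with uniformly bounded derivatives whose Hessian is $Q$ on the central half of the period cell. Increase $\zeta$ from zero along

$$\beta_e=\hat\beta-\zeta t_N(\nabla^2\psi)(e/L)+\beta'(\zeta),$$

where the constant $\beta'(\zeta)$ maintains criticality. Continue for as long as the boxes down to depth $n_0$ have $1-p\le\eta_0/2$ and $m\le10\epsilon^2e^{-\Lambda_l}$.

In this range, $r_e/(2e^{-\Lambda_N/2})$ is $1+O(\eta_0)$ outside a fraction $\eta_0$ of $\mathbb T$. Its mean square is bounded by an absolute constant. By Hölder's inequality it is therefore within $O(\eta_0^{1/6})$ of 1 in the normalized $L^{3/2}$ norm. Equation (5) then gives $\dot\beta'=O(\eta_0^{1/6})t_N$, and so $|\dot\theta|\lesssim t_N$.

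By (11), a box at depth $n\le n_0$ has $\tau\lesssim2^{-n}$. A deeper box has $\tau\lesssim2^{-n}\Delta_N^{-1/2}\lesssim2^{-0.9n}$. Hence $\mathcal R\lesssim2^{-n/2}$ at depth $n$, and $|\dot p|,|\dot\eta(\mathbb T)|\lesssim1$.

Down to depth $n_0$ the twentieth-power term in (10) vanishes, so the exponent $19/20$ in (12) can be replaced by 1 there. Deeper boxes contribute $O(2^{-n_0/3})$. Thus $|\dot m|\lesssim\Delta_N$ for the boxes being monitored. The deformation therefore continues up to a constant $\zeta_0$, with $\eta(\mathbb T)\lesssim\zeta+N^{-1/4}$.

Now apply (7) to $\mathbb T$. We have $\dot\theta_e=[\sqrt2+O(\epsilon)]\dot\beta_e$, and the logarithm belongs to $L^3$. With the constant chosen in (22), it follows that $\Phi=L\psi(x/L)+\text{harmonic}$, up to $O(\eta_0^{1/6})L$ and the error in (7).

Subtract from $\dot S$ the linear function with the same periods. The remaining harmonic term is periodic within these errors, and so is constant within them. Use frames in which both periods lie in the plane $h=0$ and the first equals $(L,0)$. Integration in $\zeta$ gives

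$$S=(\text{linear},\ \zeta L\psi(x/L))+\text{const}+\left[O(\eta_0^{1/6})+O(\zeta^c)+o_N(1)\right]\zeta L .$$

The linear map is the identity up to $O(\zeta)+o_N(1)$.

Rotating and rescaling $f$ makes $H_{ff}$ any positive multiple of $h+\operatorname{Re}(e^{i\vartheta}z)$. We can therefore prescribe its linear part at $y$. A slight further rotation makes $f$ nowhere zero. It remains to take $\eta_0$ small, then $\zeta_0$ small, and then $N$ large. ∎

*Decay of correlations.* We now prove the Theorem. First take $\beta=\beta_N-\zeta t_N/10$, with independent bonds on the whole plane.

Divide the plane into cells of side $L/8$. Call a cell *regular* if the bonds in the $L\times L$ square centred on it realize the event of Lemma 5. Regularity has a finite range of dependence. Let $H$ be as in (F1), and keep all windows away from its source $a$.

Let $P$ be smooth on the window at a vertex $y$ of a regular cell. Assume that $L\|D^2P\|\le\frac12\zeta|\nabla P(y)|$ and $L^2\|D^3P\|\lesssim\zeta^2|\nabla P(y)|$. Put $\mathcal K=L\nabla^2P/(\zeta|\nabla P|)$, evaluated at $y$. Then

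$$\begin{aligned}&H-P\text{ is maximal over the window at }y&&\Longrightarrow\ \mathcal K\ge0.08,\\&H-P\text{ is minimal at }y\text{, and the window lies in }\Omega&&\Longrightarrow\ \mathcal K\le0.12.\end{aligned} \tag{23}$$

To see the first implication, use Lemma 5 with $\mathbf k=\nabla P(y)$ and $Q=LD^2P(y)/(\zeta|\mathbf k|)+I/200$. Then $H-H_{ff}$ is strictly larger at $y$ than on the boundary of the window. If $\mathcal K<0.08$, then $\beta_e\ge\beta$, which contradicts Lemma 1. The second implication follows in the same way, with $-I/200$.

Set $R=20L/\zeta$, and consider $e^{-\zeta|x|/4L}-e^{-3\zeta R/4L}$ on $R\le|x|\le3R$. This function has $\mathcal K\ge0.2$, and its negative has $\mathcal K<0$. Using its multiples in (23) gives

$$\min_{\text{disc of radius }2R}U\ \ge\ c\min_{\text{disc of radius }R}U, \tag{24}$$

whenever the concentric disc of radius $4R$ meets only regular cells and $U\ge0$ on it. Here $U$ may be $\text{const}-H$. If the disc lies in $\Omega$, it may also be $H$.

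**Lower bound on $\Gamma$.** Take $a=0$, and let $\Omega$ increase to a half-plane along a subsequence on which $f$ converges.

The limiting $H$ is positive in the interior. Indeed, a zero at a white vertex forces $f=0$ on an adjacent square, by the white version of (4). A zero at a black vertex forces $f=0$ on all adjacent squares. The zeros would then spread to $a$, where $H=1$.

For large $N$ the half-plane almost surely contains an infinite directed path whose $4R$-neighbourhood is regular, by comparison with oriented percolation [18]. Iterating (24) gives $H(y)\ge c(\omega)e^{-C|y|/L}$ along this path.

On the other hand, $H(y)\le\sum f(k)^2$ along any lattice path from $y$ to the boundary. Choose one of length $O(|y|)$ that stays at distance at least $c|y|$ from $a$. Then (F1) and Griffiths' inequality give

$$\Gamma(n)\ge e^{-Cn/L}\qquad\text{for all large }n,\text{ almost surely.} \tag{25}$$

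**Upper bound on $\mathbb E\Gamma$.** Let $\Omega$ have width $n=N^2L$ and height $2n$, with $a$ on its left side. Let $x_1$ be the coordinate across it, and put

$$\mathcal H(\rho)=\max\{H(x):x_1\ge\rho\}.$$

This function is nonincreasing. We call its decrease over an interval its *drop* there.

There are $O(N^4)$ cells within distance $n$ of $\Omega$. Fix $c_1>0$. Except with probability $e^{-N^2}$, at most $c_1N^2$ of these cells are irregular. Let $I_i=[\rho_i,\rho_i']\subset[L,2n]$ be the successive maximal intervals whose columns are regular and whose length is at least $R_1$, a large multiple of $R$. Let $k_i$ be the number of irregular cells in the gap after $I_i$.

The function $e^{-\zeta x_1/20L}$ has $\mathcal K=0.05$. So (23) gives, for $\rho\in I_i$,

$$\mathcal H(\rho)-\mathcal H(\rho_i')\le2e^{-\zeta(\rho-\rho_i)/20L}\left[\mathcal H(\rho_i)-\mathcal H(\rho_i')\right]. \tag{26}$$

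In particular, at least half of the drop over $I_i$ occurs within $R_1/2$ of its left end.

To cross a gap, take $U=\mathcal H(\rho_i'-10R)-H$. By the maximum principle, $\mathcal H(\rho_i'-5R)$ is attained next to the line $x_1=\rho_i'-5R$. Join that point to the region beyond $\rho_{i+1}+R_1/2$ by $O(k_i)$ discs that avoid the irregular cells. By (24), the drop over $[\rho_i'-10R,\rho_i'-5R]$ is at least $e^{-Ck_i}$ times the drop over the gap and $I_{i+1}$ together. Combining this with (26) gives

$$\text{drop}(\text{gap}\cup I_{i+1})\le e^{Ck_i-c|I_i|/L}\ \text{drop}(I_i).$$

The gaps have total length $O(c_1n)$, and $\mathcal H$ vanishes beyond $\Omega$. For small $c_1$ it follows that $H\le e^{-cN^2}$ on the right side of $\Omega$. By (F1), $\mathbb E\langle\sigma_a\sigma_x\rangle_\Omega\le e^{-cN^2}$ for every $x$ on that side.

Let $Y(n)=\mathbb E\sum_{x\in\partial\Omega'}\langle\sigma_0\sigma_x\rangle_{\Omega'}$, where $\Omega'$ is the square of half-side $n$ centred at the origin. Apply the Simon–Lieb inequality [19] in the half of $\Omega'$ containing $x$. This gives $Y(n)\le Cn^2e^{-cN^2}$ at $n=N^2L$.

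For every $n$, the same inequality gives $\mathbb E\Gamma(2n)\le Y(n)$. Applied in two disjoint squares, whose bonds are independent, it gives $Y(2n+2)\le CnY(n)^2$. Since $N^2\gg\ln(N^2L)$, repeated doubling yields

$$\mathbb E\,\Gamma(n)\le e^{-cn/L}\qquad\text{for all large }n. \tag{27}$$

By the Borel–Cantelli lemma, (27) also bounds $\Gamma$ almost surely, with a smaller $c$. Conversely, (25) bounds $\mathbb E\Gamma$ from below. Both decay rates are thus $\asymp1/L$.

**Location of $T_c$.** Exchanging the colours proves the same statements for the dual spins at $\beta=\beta_N+\zeta t_N/10$. The decay of $Y$ implies zero magnetization. Exponential decay of the dual correlations excludes large dual circuits in the Fortuin–Kasteleyn representation, and so implies order.

Hence $|\beta_c-\beta_N|\le\zeta t_N/10$ for every fixed $\zeta\le\zeta_0$ and all large $N$. That is, $\beta_N=\beta_c+o(t_N)$, uniformly in $\epsilon$.

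Given a small $t$, take the largest $N$ with $\zeta_0t_N\ge20|\beta-\beta_c|$. By (22), the number $\zeta=10|\beta-\beta_N|/t_N$ lies in a fixed compact subset of $(0,\zeta_0]$, and $L\asymp\xi_*(t)$. Equations (25) and (27) now give the Theorem. ∎

In conclusion, weak bond disorder leaves the Ising value $\nu=1$ unchanged and multiplies the correlation length by the square root of a logarithm. This holds for averaged and typical correlations alike. Since the bounds are uniform in $\epsilon$, they also place the crossover from pure behaviour at $\ln(1/t)\sim\epsilon^{-2}$.

Equation (22) shows that the temperature variable at length $L$ is reduced by a factor of order $(1+\epsilon^2\ln L)^{-1/2}$, as in the renormalization-group analysis of Ref. [6]. This suggests reading the factor $(1-b\ln L)^{1/2}$ fitted in Ref. [4] as an approximation valid for small $b\ln L$.

The Theorem does not give the exact amplitude, and it does not cover strong disorder. It allows distributions with almost all their weight on two values, but not the strictly two-valued distribution of Ref. [4], because the proof differentiates with respect to the bonds.
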